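# The three-dimensional Vlasov–Poisson limit for Coulomb particles without cutoff and with noise of order (log N)¹⁰/N

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the three-dimensional Vlasov–Poisson equation from $N$ point charges that interact through the exact repulsive Coulomb force. The charges feel a vanishing velocity diffusion, which may be as small as $(\log N)^{10}/N$. For smooth data with Maxwellian tails, the $k$-particle marginals converge in total variation at rate $(k\log^5N/N)^{1/2}$ on every finite time interval. With polynomially small noise, the limit was previously known only for forces less singular than Coulomb, and without a rate.

## 1. Introduction and results

Let $K(x)=x/|x|^3$ on $\mathbb R^3$. Consider
$$
dX_i=V_i\,dt,\qquad dV_i=\frac1N\sum_{l\ne i}K(X_i-X_l)\,dt+\sqrt{2\nu}\,dB_i,\qquad 1\le i\le N, \tag{1.1}
$$
with independent Brownian motions and independent initial data of density $f_0$. The total energy minus $3N\nu t$ is a local martingale, so the solution $Z_t$ is global and has no collisions. As $N\to\infty$ and $\nu\to0$, the expected limit is the Vlasov–Poisson equation
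$$
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=K*\rho,\qquad \rho=\int f\,dv. \tag{1.2}
$$

### Previous results

* **No noise and no cutoff.** Hauray and Jabin [7] treated forces of size $|x|^{-s}$ with $s<1$. Bresch, Duerinckx and Jabin [1] treated $K\in L^2_{\rm loc}$, which means $s<3/2$ in dimension three. Duerinckx and Jabin [3] passed slightly beyond $L^2_{\rm loc}$ and obtained the two-dimensional Coulomb case. The three-dimensional Coulomb force has $s=2$.
* **Coulomb force with a cutoff.** Lazarovici and Pickl [11] allowed a cutoff at distance $N^{-1/3+\epsilon}$. Feistl-Held and Pickl [5] reduced it to $N^{-5/12+\epsilon}$.
* **Coulomb force with fixed noise.** The limit is then the Vlasov–Poisson–Fokker–Planck equation. Building on Bresch, Jabin and Soler [2], Feng and Wang [6] derived it for short times. Jiang and Wu obtained the rate $C^kN^{-b}$, $b<1/3$, for short times [8], and $C^kN^{-be^{-cT}}$ on any interval $[0,T]$ [9]. Their constants depend on $\nu$. A diagonal argument based on such results can reach (1.2) only if $\nu\to0$ sufficiently slowly.
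* **Vanishing noise.** Nam and Nguyen [13] derived the Vlasov equation for all $s<2$ when $\nu=N^{-\delta}$, $1/2<\delta<1$, with weak convergence and no rate. They list three open problems: the Coulomb force, a convergence rate, and the removal of the noise.

We solve the first two problems for repulsive forces and the class of data below. Our range of $\nu$ contains theirs.

### New results

Fix an integrable $C^1$ function $\sigma:\mathbb R^3\to(0,1]$ with $\nabla\log\sigma$ bounded, such as $\langle x\rangle^{-4}$. Assume that the probability density $f_0\in C^2$ satisfies, for some $C_0$,
$$
f_0\ge\sigma(x)e^{-|v|^2/2-C_0\langle v\rangle},\qquad 
|\nabla^k_{x,v} f_0|\le\sigma(x)e^{-|v|^2/2+C_0\langle v\rangle}\quad(k=0,1,2). \tag{1.3}
$$
There is no smallness or stability assumption. For instance, two-stream data are allowed. Let $f$ solve (1.2), and let $F_{N,k}(t)$ be the law of $k$ of the particles.

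**Theorem 1.** *Assume (1.3) and let $T>0$. There is $C=C(f_0,T)$ such that, for all large $N$, all $1\le k\le N$ and all*
$$
\frac{(\log N)^{10}}N\le\nu\le N^{-1/2}, \tag{1.4}
$$
*we have*
$$
\sup_{t\le T}\|F_{N,k}(t)-f(t)^{\otimes k}\|_{\rm TV}\le C\sqrt{\frac{k(\log N)^5}{N}} .
$$
*Moreover, for every $t\le T$ and every Borel function $|\phi|\le1$,*
$$
\mathbb P\Big(\Big|\frac1N\sum_i\phi(X_i(t),V_i(t))-\int\phi f(t)\Big|>\frac{2(\log N)^{5/2}}{\sqrt N}\Big)\le\frac{C(\log N)^{15}}N .
$$

The second estimate is at the central-limit scale, up to logarithms. Both estimates follow from a large-deviation bound. Call $m$ *admissible* if
$$
(\log N)^5\le m\le\min\{N^{1/12},(N\nu)^{1/2}\}.
$$
Let $\Omega_m$ be the event that all initial distances exceed $2m/N$. A union bound gives $\mathbb P(\Omega_m^c)\le Cm^3/N$.

**Theorem 2.** *Assume (1.3) and (1.4). There are $c>0$ and $N_0$, depending only on $f_0$ and $T$, with the following property. For $N\ge N_0$, admissible $m$, $t\le T$ and Borel $\mathcal A\subset\mathbb R^{6N}$,*
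$$
f(t)^{\otimes N}(\mathcal A)\le e^{-m}\quad\Longrightarrow\quad \mathbb P(\Omega_m\cap\{Z_t\in\mathcal A\})\le e^{-cm}.
$$

**Corollary 3 (approximate solutions).** *In the same setting, let $\mathbb P'$ be an exchangeable path law on $[0,T]$ with initial law $f_0^{\otimes N}$. Let $I$ be its relative entropy with respect to the law of (1.1). Then its marginals satisfy*
$$
\sup_{t\le T}\|F'_{N,k}(t)-f(t)^{\otimes k}\|_{\rm TV}\le C\Big(\sqrt{km/N}+\frac{1+I}m\Big).
$$

We do not treat $\nu=0$, attractive forces, or compactly supported data. For comparison with (1.4), kinetic theory predicts that Coulomb encounters themselves generate a velocity diffusion of order $(\log N)/N$.

### Method

Our method resembles the duality approach to coarse-graining of Duong, Lamacz, Peletier and Sharma [4]. There, an approximate solution is estimated through the dual equation. Coarse-graining is performed on the test functions, which are chosen so that the singular Hamiltonian terms drop out. The velocity Fisher information absorbs the remaining error force.

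Here the approximate solution is $f^{\otimes N}$. Its rate functional is infinite, because $K\notin L^2_{\rm loc}$. We coarse-grain the dual solution to at most $m$ particles. The error force can then be absorbed as soon as $N\nu$ exceeds a power of $\log N$.

Several tools come from other work. Dual correlations and their a priori bound are from [1]. The combination of a Morawetz multiplier with weak diffusion is from [13]. Energy weights are from [2], and the use of a Gibbs factor is related to [6].

Two ingredients handle the Coulomb endpoint. First, the dual correlations are twisted by a short-range Gibbs factor, which makes them compatible with energy weights. Second, the Morawetz functional is normalized by the local particle number. The logarithmic divergence then costs only a factor $e^{o(m)}$, which a large-deviation estimate tolerates.

## 2. Setup

Constants $C,c$ depend only on $f_0$ and $T$, and $N$ is large. Points of $\mathbb R^6$ are written $z=(x,v)$ and $w=(y,u)$. Put
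$$
L=\log N,\qquad d=m/N,\qquad \ell=m^{-1/2},\qquad\kappa=m^2/N .
$$
Admissibility gives $d\le\kappa\le N^{-1/2}$, $m^8\le N^{2/3}$ and $L^2/\sqrt m\le L^{-1/2}$.

**The limit solution.** By Lions and Perthame [12], data satisfying (1.3) have a global classical solution with $E$ bounded on $[0,T]\times\mathbb R^3$. Along a characteristic, $v$ changes by at most $C$ and $x$ by at most $C\langle v\rangle$. The envelopes in (1.3) therefore change by a factor at most $e^{C\langle v\rangle}$.

It follows that $\rho$ is bounded, $E$ is log-Lipschitz, and the flow and $\rho$ are Hölder continuous. Two applications of Schauder estimates bound $\nabla E$ and $\nabla^2E$, and hence the first two derivatives of the flow. Thus, on $[0,T]$,
$$
f\ge c\,\sigma(x) e^{-0.55|v|^2},\qquad f+|\nabla_{x,v}f|+|\Delta_vf|\le C\bar f,\qquad \bar f:=\sigma(x) e^{-0.45|v|^2}. \tag{2.1}
$$

**Regularization.** Until Section 8, $K$ in the particle system denotes $x/r^3=-\nabla(1/r)$, where $r=r(x)=(|x|^2+\varepsilon^2)^{1/2}$ and $0<\varepsilon\le1/N$. We leave $f$ and $E$ unchanged, so $|K*\rho-E|\le C\varepsilon$. All estimates are uniform in $\varepsilon$, and we will let $\varepsilon\to0$ at fixed $N$.

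Fix a smooth radial $\chi$ with $1_{B_1}\le\chi\le1_{B_2}$, and set
$$
j(x)=\exp\Big(-\frac{\chi(x/d)}{Nr(x)}\Big).
$$
Then $0<j\le 1$, $j=1$ for $|x|\ge2d$, and
$$
N|\nabla j|\le Cj|K|1_{|x|\le2d}. \tag{2.2}
$$

**Configurations.** Let $\Gamma$ be the space of finite configurations $\xi$ in $\mathbb R^6$. A function on $\Gamma$ is a sequence of symmetric functions. Let $\lambda$ be the measure $\frac{N^n}{n!}dz_1\cdots dz_n$ on $\{|\xi|=n\}$, with $\lambda(\{\emptyset\})=1$. Then
$$
\int\sum_{\alpha\subset\xi}\phi(\alpha,\xi\setminus\alpha)\,d\lambda=\iint\phi\,d\lambda\,d\lambda,\qquad
\int\sum_{z\in\xi}\phi(z,\xi\setminus z)\,d\lambda=N\iint\phi\,dz\,d\lambda. \tag{2.3}
$$
Let $\Gamma_m=\{|\xi|\le m\}$, and let $\|\cdot\|$ be the norm of $L^2(\Gamma_m,\lambda)$.

We write $\phi_\alpha(\xi)=\phi(\xi\cup\alpha)$, and in particular $\phi_z$ and $\phi_{zw}$. For a function $\gamma$ of one point, $\gamma^\xi=\prod_{z\in\xi}\gamma(z)$. For $\xi=\{z_i\}$, put $x_{il}=x_i-x_l$, $v_{il}=v_i-v_l$, and
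$$
J(\xi)=\prod_{i<l}j(x_{il}),\qquad h_y(\xi)=\prod_ij(x_i-y),\qquad
H(\xi)=\sum_i\Big(1+\frac{|v_i|^2}2\Big)+\frac1N\sum_{i<l}\frac1{r(x_{il})}.
$$

The Möbius transform is $\mathsf D\phi(\xi)=\sum_{\eta\subset\xi}(-1)^{|\xi\setminus\eta|}\phi(\eta)$. Expanding the sums gives
$$
\begin{aligned}
\mathsf D(\phi_\alpha)&=\sum_{\alpha'\subset\alpha}(\mathsf D\phi)_{\alpha'},\\
\mathsf D\Big[\eta\mapsto\sum_{\alpha\subset\eta}\phi(\alpha,\eta\setminus\alpha)\Big](\xi)&=\sum_{\alpha\subset\xi}\mathsf D[\phi(\alpha,\cdot)](\xi\setminus\alpha),\\
\mathsf D[\eta\mapsto\gamma^\eta\phi(\eta)](\xi)&=\sum_{\eta\subset\xi}(\gamma-1)^{\xi\setminus\eta}\gamma^\eta\,\mathsf D\phi(\eta).
\end{aligned}\tag{2.4}
$$

## 3. The coarse-grained dual equation

On configurations of any size define
$$
\mathcal L=\sum_i\Big(v_i\cdot\nabla_{x_i}+\frac1N\sum_{l\ne i}K(x_{il})\cdot\nabla_{v_i}+\nu\Delta_{v_i}\Big),
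$$
$$
\mathcal T=\sum_i\Big(v_i\cdot\nabla_{x_i}+\Big[E(x_i)+\frac1N\sum_{l\ne i}K(x_{il})\Big]\cdot\nabla_{v_i}\Big).
$$
Fix $t_*\le T$ and a symmetric function $\Phi(t_*)\in C_b^\infty(\mathbb R^{6N};[0,1])$. Let $\Phi$ solve $(\partial_t+\mathcal L)\Phi=0$ on $[0,t_*]$. Extend $\Phi$ by zero to $|\xi|\ne N$. Then $0\le\Phi\le1$. At fixed $\varepsilon$ its phase-space derivatives are bounded, which justifies the integrations by parts below.

Let $\omega$ be a Poisson process of intensity $Nf(t)$. Its law is $e^{-N}f^\xi\,d\lambda(\xi)$. Define
$$
\Psi=J\Phi,\qquad Q(\xi)=\mathbb E\,\Psi(\xi\cup\omega),\qquad P=Q/J,\qquad U=\mathsf DP .
$$
Our aim is to estimate
$$
\Lambda(t):=U(t,\emptyset)=\mathbb E\Psi(\omega)=\frac{e^{-N}N^N}{N!}\int J\,\Phi(t)\,f(t)^{\otimes N}. \tag{3.1}
$$

Introduce the commuting operators $\mathsf T_y=\mathsf Dh_y\mathsf D^{-1}$, which are given explicitly by the last line of (2.4). Put
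$$
\mathsf F_x=\int(jK)(x-y)\rho(y)\,\mathsf T_y\,dy-E(x),
$$
$$
b_1(z,w)=(jK)(y-x)\cdot\nabla_uf(w),\qquad b_2(z,w)=N\nabla j(x-y)\cdot(v-u)f(w).
$$

**Lemma 4.** *We have $(\partial_t+\mathcal T+\nu\sum_i\Delta_{v_i})U=R_1+\dots+R_6$, where*
$$
\begin{aligned}
R_1(\xi)&=-\frac1N\sum_{z\ne w\in\xi}K(x-y)\cdot\nabla_vU(\xi\setminus w),\\
R_2(\xi)&=-\sum_{z\in\xi}\operatorname{div}_v\Big[\mathsf F_xU_z+\int(jK)(x-y)f(w)\,\mathsf T_yU_{zw}\,dw\Big](\xi\setminus z),\\
R_3(\xi)&=\sum_{z\in\xi}\int(b_1+b_2)\,\mathsf T_y[U+U_z+U_w+U_{zw}](\xi\setminus z)\,dw,\\
R_4&=N\iint(b_1+\tfrac12b_2)f(z)\,\mathsf T_x\mathsf T_yU_{zw}\,dz\,dw,\\
R_5&=N\int\big(\nabla_uf(w)\cdot\mathsf F_y-\nu\Delta_uf(w)\big)\mathsf T_yU_w\,dw,\\
R_6&=N\iint b_2f(z)\,\mathsf T_x\mathsf T_y[U_w+\tfrac12U]\,dz\,dw .
\end{aligned}
$$

*Proof.* We have $(\partial_t+\mathcal L)\Psi=\Psi\sum_{i<l}\nabla\log j(x_{il})\cdot v_{il}$ and
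$$
\partial_tQ(\xi)=\mathbb E\,\partial_t\Psi(\xi\cup\omega)+N\int\partial_tf(w)\,Q_w(\xi)\,dw .
$$
Convert sums over points of $\omega$ into integrals by (2.3), integrate by parts in those points, and use (1.2). Then divide by $J(\xi)$. This cancels the terms $\nabla\log j(x_{il})\cdot v_{il}$ with both points in $\xi$. Since $J(\xi\cup w)=h_y(\xi)J(\xi)$, the result is
$$
\begin{aligned}
(\partial_t+\mathcal L)P(\xi)={}&\sum_{z\in\xi}\int\big[-(jK)(x-y)f(w)\cdot\nabla_v+b_1+b_2\big](h_yP_{zw})(\xi\setminus z)\,dw\\
&+N\iint(b_1+\tfrac12b_2)f(z)\,(h_xh_yP_{zw})(\xi)\,dz\,dw\\
&-N\int(E\cdot\nabla_uf+\nu\Delta_uf)(w)\,(h_yP_w)(\xi)\,dw .
\end{aligned}
$$
Apply $\mathsf D$ and use (2.4). On the left, $\mathsf D\mathcal LP=\mathcal LU-R_1$. After adding $\sum_iE(x_i)\cdot\nabla_{v_i}U$ to both sides, the first line becomes $R_2+R_3$.

In the other two lines, $P_{zw}$ becomes $U+U_z+U_w+U_{zw}$ and $P_w$ becomes $U+U_w$. A term in which $\nabla_uf$ or $\Delta_uf$ multiplies $U$ or $U_z$ vanishes on integrating in $u$. The kernel $b_2(z,w)f(z)$ is symmetric. The remaining terms are therefore $R_4+R_5+R_6$. ∎

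## 4. An a priori bound

**Lemma 5.** *At every time, $\displaystyle\int_\Gamma8^{-|\xi|}f^\xi\,J\,U^2\,d\lambda\le C\Lambda^{1/2}\le C$.*

*Proof.* Call a configuration *clustered* if each of its points has another of its points within spatial distance $2d$. The empty configuration is clustered.

The function $\mu=\mathsf D(1/J)$ vanishes on configurations that are not clustered, since an isolated point does not affect $J$. Also $|\mu(\alpha)|\le2^{|\alpha|}/J(\alpha)$. Since $1/J(\eta)=\sum_{\alpha\subset\eta}\mu(\alpha)$, (2.4) gives
$$
U(\xi)=\sum_{\alpha\subset\xi}\mu(\alpha)\,\mathsf D(Q_\alpha)(\xi\setminus\alpha).
$$
The Fock space isometry for square-integrable Poisson functionals [10, Theorem 1.1], applied to $\Psi(\alpha\cup\omega)$, states that
$$
\int\big(\mathsf D(Q_\alpha)(\eta)\big)^2f^\eta\,d\lambda(\eta)=\mathbb E\,\Psi(\alpha\cup\omega)^2 .
$$
The right side is at most $J(\alpha)\,\mathbb E\Psi(\alpha\cup\omega)$.

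Now apply Cauchy–Schwarz to the sum over $\alpha$, and use $J(\xi)\le J(\alpha)$ and (2.3). The integral in the lemma is at most
$$
\int_{\alpha\text{ clustered}}f^\alpha\,\mathbb E\Psi(\alpha\cup\omega)\,d\lambda(\alpha)\le\mathbb E[\Psi(\omega)2^{k(\omega)}]\le\Lambda^{1/2}\big(\mathbb E4^{k(\omega)}\big)^{1/2},
$$
where $k(\omega)$ is the number of non-isolated points of $\omega$.

A graph on $n$ vertices with no isolated vertex has a dominating set of size at most $n/2$: take the smaller colour class of a spanning forest. Hence $n$ independent points of density $f$ are clustered with probability at most $2^n(Cnd^3)^{n/2}$. The non-isolated points of $\omega$ form a clustered configuration, so
$$
\mathbb E4^{k(\omega)}\le1+\sum_{n\ge2}\frac{(8N)^n}{n!}(Cnd^3)^{n/2}\le1+\sum_{n\ge2}\Big(\frac{C'N^2d^3}n\Big)^{n/2}.
$$
This is bounded because $N^2d^3=m^3/N\le1$. ∎

## 5. The weight

### A locally normalized Morawetz functional

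Let $\zeta(x)=\exp(1-\langle x/\ell\rangle)$ and $a(x)=r(x)\chi(x/\ell)$. On a configuration define
$$
n_i=\sum_l\zeta(x_{il})\ge1,\qquad a_i=\sum_{l\ne i}a(x_{il}),\qquad A=\sum_i\frac{a_i}{n_i},\qquad M=\sum_iv_i\cdot\nabla_{x_i}A .
$$
Put
$$
q(x,v)=\frac{|x\times v|^2}{r^3}+\frac{|x|^2}{Nr^4}.
$$

**Lemma 6.** *Uniformly over all configurations, $|\nabla_{x_i}A|\le C$, $|M|\le CH$, and*
$$
|M(\xi\cup w)-M(\xi)|\le CH(\xi\cup w)^{1/2}, \tag{5.1}
$$
$$
\mathcal TM\ge c\sum_{i\ne l,\ |x_{il}|\le\ell}\frac{q(x_{il},v_{il})}{n_i}-\frac C\ell H. \tag{5.2}
$$

*Proof.* Divide space into cubes of side $\ell$. Each $n_i$ is at least a constant times the number of points in the cube of $x_i$. Summing over cubes gives
$$
\sup_y\sum_i\frac{\zeta(x_i-y)}{n_i}\le C. \tag{5.3}
$$
We also have
$$
|a|\le C\ell\zeta,\qquad|\nabla a|+\ell|\nabla\zeta|+\ell^2|\nabla^2\zeta|\le C\zeta,\qquad \nabla^2a\ge1_{|x|\le\ell}\nabla^2r-C\zeta/\ell. \tag{5.4}
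$$
Thus $|\nabla_{x_l}(a_i/n_i)|$ is at most $C$ if $l=i$, and at most $C\zeta(x_{il})/n_i$ otherwise. By (5.3), $|\nabla_{x_l}A|\le C$, and so $|M|\le CH$.

Let primes denote derivatives along the free motion $x_i+sv_i$. Then
$$
M=\sum_i\Big(\frac{a_i'}{n_i}-\frac{a_in_i'}{n_i^2}\Big).
$$
Let $\bar v$ be the largest speed in $\xi\cup w$. The quantities $n_i$, $a_i/\ell$, $a_i'/\bar v$ and $\ell n_i'/\bar v$ are $O(n_i)$. Inserting $w$ changes each by $O(\zeta(x_i-y))$. The $i$-th summand therefore changes by $O(\bar v\,\zeta(x_i-y)/n_i)$, and the new summand is $O(\bar v)$. With (5.3), this proves (5.1).

Next put $\bar v_i^2=n_i^{-1}\sum_l\zeta(x_{il})|v_{il}|^2$. By (5.3), $\sum_i\bar v_i^2\le C\sum_i|v_i|^2$. By (5.4) and Cauchy–Schwarz,
$$
|a_i'|+\ell|n_i'|\le Cn_i\bar v_i,\qquad \ell^2|n_i''|\le Cn_i\bar v_i^2 .
$$
The quotient rule gives, for arbitrary vectors $v_i$,
$$
A''\ge\sum_{i\ne l,\ |x_{il}|\le\ell}\frac{v_{il}\cdot\nabla^2r(x_{il})v_{il}}{n_i}-\frac C\ell\sum_i|v_i|^2. \tag{5.5}
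$$
Here $v\cdot\nabla^2r(x)v\ge|x\times v|^2/r^3\ge0$.

To treat the forces, fix $i\ne l$. Move these two points to $\frac12(x_i+x_l)\pm\frac s2x_{il}$, for $-1\le s\le1$. Since $A$ is symmetric, it is even in $s$, so its derivative vanishes at $s=0$. If $|x_{il}|\le\ell$, then $n_i$ changes by a bounded factor along this path. Integrate (5.5) over $0\le s\le1$, keeping only the term $(i,l)$ of the first sum. This gives
$$
x_{il}\cdot(\nabla_{x_i}-\nabla_{x_l})A\ge c\,1_{|x_{il}|\le\ell}\frac{|x_{il}|^2}{n_i\,r(x_{il})}-\frac C\ell|x_{il}|^2. \tag{5.6}
$$
Finally,
$$
\mathcal TM=A''+\sum_iE(x_i)\cdot\nabla_{x_i}A+\frac1{2N}\sum_{i\ne l}\frac{x_{il}\cdot(\nabla_{x_i}-\nabla_{x_l})A}{r(x_{il})^3}.
$$
The negative terms from (5.6) sum to at most $C/\ell$ times the potential energy. This proves (5.2). ∎

### Definition and properties of the weight

Fix $[t_0,t_1]\subset[0,t_*]$ of length at most $\tau\le1$. We choose $\tau$ in Section 7, and no constant before that depends on it. Set
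$$
\beta(t)=1.3+\frac{t_1-t}{5\tau}\in[1.3,1.5],\qquad W=\theta^{|\xi|}\sigma^\xi\exp\Big(-\beta H+\frac M{\sqrt{m+H}}\Big).
$$
For large $N$ we have $|M|/\sqrt{m+H}\le H/10$. By (2.1), we can fix a constant $\theta>0$ such that
$$
e^{H/10}W\le\theta^{|\xi|}\sigma^\xi e^{-1.1H}\le8^{-|\xi|}f^\xi J. \tag{5.7}
$$

Let $k(x)=|K(x)|1_{|x|>\ell}$. For $i\ne l$ define
$$
g_{il}=\begin{cases}\dfrac{q(x_{il},v_{il})}{\sqrt m\,n_i},&|x_{il}|\le\ell,\\[3mm] \dfrac{k(x_{il})}{\sum_{s\ne i}k(x_{is})},&|x_{il}|>\ell,\end{cases}
\qquad G=1_{H\le m}\sum_{i\ne l}g_{il}.
$$
Finally, let $p(w)=\sigma(y)^{1/2}e^{-|u|^2/40}$.

**Lemma 7.** *There is $c_0>0$ such that*
$$
(\partial_t+\mathcal T)\log W\ge c_0G+\Big(\frac1{5\tau}-C\Big)H,\qquad|\nabla_{v_i}\log W|\le C\langle v_i\rangle. \tag{5.8}
$$
*Moreover,*
$$
\langle u\rangle\sqrt{W_w}\le Cp(w)\sqrt W\quad\text{on }\Gamma, \tag{5.9}
$$
$$
\langle u\rangle\bar f(w)\,h_y\sqrt W\le Cp(w)\sqrt{W_w}\quad\text{on }\Gamma_{m+1}. \tag{5.10}
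$$

*Proof.* The internal forces conserve $H$, so $|\mathcal TH|=|\sum_iE(x_i)\cdot v_i|\le CH$. Also $|\mathcal T\log\sigma^\xi|\le CH$. The terms $g_{il}$ with $|x_{il}|>\ell$ sum to at most $|\xi|\le H$. Since $\ell\sqrt m=1$, Lemma 6 gives (5.8).

Inserting $w$ raises $H$ by $\delta H=1+|u|^2/2+\Pi$, where $\Pi=N^{-1}\sum_i1/r(x_i-y)$. By (5.1) and $|M|\le CH$, it changes $M/\sqrt{m+H}$ by at most
$$
C+C\,\delta H/\sqrt m\le C+\delta H/10 .
$$
Hence
$$
c\,\sigma(y)e^{-1.6\,\delta H}\le W_w/W\le C\sigma(y)e^{-1.2\,\delta H}.
$$
The upper bound gives (5.9). On $\Gamma_{m+1}$ we have $h_y\le e^{-\Pi+|\xi|/(Nd)}\le Ce^{-\Pi}$. The lower bound then gives $\bar f(w)^2h_y^2W\le C\sigma(y)e^{-0.1|u|^2}W_w$, which implies (5.10). ∎

Set $\psi=\sqrt W\,|U|$ and
$$
\mathcal E=\|\psi\|^2,\qquad\mathcal X=\|\sqrt H\psi\|^2,\qquad\mathcal G=\|\sqrt G\psi\|^2,\qquad
\mathcal I=\nu\int_{\Gamma_m}W\sum_i|\nabla_{v_i}U|^2d\lambda,
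$$
$$
\mathcal R=\int_{\{H>m\}}H^4\psi^2\,d\lambda,\qquad\mathcal Y=\mathcal X+L^2\sqrt m\,\mathcal E+N^2\mathcal R .
$$
The integral $\mathcal R$ runs over configurations of all sizes. Lemma 5 and (5.7) give
$$
\mathcal E\le C\Lambda^{1/2},\qquad\mathcal R\le Ce^{-m/20}. \tag{5.11}
$$
Since $H\ge|\xi|$, (2.3) gives
$$
N\int\langle v\rangle^2\|\psi_z\|^2\,dz\le2(\mathcal X+\mathcal R)\le2\mathcal Y. \tag{5.12}
$$

## 6. Operator estimates

### The operators $\mathsf T_y$

Let $\gamma_y(z)=C_1p(z)1_{|x-y|\le2d}$, where $C_1$ is the constant in (5.9). Define
$$
\mathsf S_y\phi(\xi)=\sum_{\eta\subset\xi}\gamma_y^{\xi\setminus\eta}\phi(\eta).
$$
This is the exponential of the operator $\phi\mapsto\sum_{z\in\xi}\gamma_y(z)\phi(\xi\setminus z)$. By Cauchy–Schwarz and (2.3), the latter has norm at most $\sqrt{mN}\,\|\gamma_y\|_{L^2}\le C\sqrt{mNd^3}=C\kappa$ on $L^2(\Gamma_m)$. Hence
$$
\|\mathsf S_y-1\|_{L^2(\Gamma_m)\to L^2(\Gamma_m)}\le C\kappa. \tag{6.1}
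$$
For every configuration $\alpha$, (2.4) and (5.9) give
$$
\sqrt{W_\alpha}\,|\mathsf T_y\phi|\le\mathsf S_y\big(h_y\sqrt{W_\alpha}|\phi|\big),\qquad
\sqrt{W_\alpha}\,|(\mathsf T_y-h_y)\phi|\le(\mathsf S_y-1)\big(\sqrt{W_\alpha}|\phi|\big).
$$
The first inequality also holds with $\mathsf T_x\mathsf T_y$, $\mathsf S_x\mathsf S_y$ and $h_xh_y$. Combining it with (5.10), we obtain on $\Gamma_m$
$$
\begin{aligned}
\langle u\rangle\bar f(w)\sqrt W\,|\mathsf T_yU_w|&\le Cp(w)\,\mathsf S_y\psi_w,\\
j(x-y)\langle u\rangle\bar f(w)\sqrt{W_z}\,|\mathsf T_yU_{zw}|&\le Cp(w)\,\mathsf S_y\psi_{zw},\\
j(x-y)\langle v\rangle\langle u\rangle\bar f(z)\bar f(w)\sqrt W\,|\mathsf T_x\mathsf T_yU_{zw}|&\le Cp(z)p(w)\,\mathsf S_x\mathsf S_y\psi_{zw}.
\end{aligned}\tag{6.2}
$$

As operators on $L^2(\Gamma_m,W_\alpha\lambda)$, uniformly in $\alpha$, $x$ and $y$, we also have
$$
\|\mathsf T_y\|\le C,\qquad\|\mathsf F_x\|\le C\kappa. \tag{6.3}
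$$
The first bound follows from (6.1). For the second, write
$$
\mathsf F_x=(K*\rho-E)(x)+\int K(x-y)\rho(y)\big[(j(x-y)h_y-1)+j(x-y)(\mathsf T_y-h_y)\big]dy.
$$
The first term is $O(\varepsilon)$, and $\mathsf T_y-h_y$ has norm $O(\kappa)$. As a function of $y$, $j(x-y)h_y(\xi)-1$ is bounded by $1$ and supported in at most $m+1$ balls of radius $2d$. Each ball contributes $O(d)$, and $md=\kappa$.

### The singular integrals

On $\Gamma_m$ define
$$
\Sigma_1(z,\cdot)=\int|K(x-y)|p(w)\,\mathsf S_y\psi_{zw}\,dw,\qquad
\Sigma_2=N\iint|K(x-y)|p(z)p(w)\,\mathsf S_x\mathsf S_y\psi_{zw}\,dz\,dw .
$$

**Lemma 8.** *We have*
$$
N^2\int\|\Sigma_1(z,\cdot)\|^2dz\le C(L^2m^{3/2}\mathcal G+\mathcal Y),\qquad
\int_{\Gamma_m}\psi\,\Sigma_2\,d\lambda\le C\sqrt{\mathcal G\mathcal Y}+C\mathcal Y .
$$

*Proof.* Write $\psi^-=\psi1_{H\le m}$ and $\psi^+=\psi1_{H>m}$.

*Step 1: replacing $\psi$ by $\psi^-$ and each $\mathsf S$ by the identity.* On a configuration containing $z$ and $w$ we have $1/r(x-y)\le NH$. Hence $|K(x-y)|\le N^{2/3}H|x-y|^{-4/3}$. Also $\sup_x\int|x-y|^{-8/3}p(w)^2dw\le C$. Cauchy–Schwarz and (2.3) therefore give
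$$
\Xi(\phi)^2:=N^2\int\Big(\int|K(x-y)|p(w)\|\phi_{zw}\|\,dw\Big)^2dz\le CN^{4/3}\int_\Gamma H^4\phi^2\,d\lambda .
$$
By Minkowski's inequality and (6.1), the replacement changes $N\Sigma_1$ and $\Sigma_2$ by at most $C\Xi(\psi^+)+C\kappa\,\Xi(\psi^-)$ in their $L^2$ norms. The square of this quantity is at most
$$
CN^{4/3}\mathcal R+Cm^8N^{-2/3}\mathcal E\le C\mathcal Y .
$$
This error is allowed in both estimates.

*Step 2: the Coulomb logarithm.* If $v_\perp$ is the component of $v$ orthogonal to $x$, then
$$
\frac{|K(x)|^2}{q(x,v)}=\frac{r^{-3}}{|v_\perp|^2+(Nr)^{-1}} .
$$
Its integral in $v$ against any translate of a fixed Gaussian is at most $Cr^{-3}\log(1+Nr)$, which is decreasing in $r$. Consequently
$$
\sup_z\int_{|x-y|\le\ell}\frac{|K(x-y)|^2}{q(z-w)}p(w)^2dw\le C\int_0^1\frac{\log(1+Ns)}s\,ds\le CL^2. \tag{6.4}
$$

*Step 3: weighted Cauchy–Schwarz.* Fix $\xi=\{z_s\}\in\Gamma_m$. Let $g$ be the weight $g_{il}$ in the configuration $\xi\cup\{z,w\}$, with $i$ at $w$ and $l$ at $z$. Then
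$$
\frac{|K(x-y)|^2}g\le1_{|x-y|\le\ell}\,\sqrt m\,\frac{|K(x-y)|^2}{q(z-w)}\Big(2+\sum_s\zeta(y-x_s)\Big)+k(x-y)\Big(k(x-y)+\sum_sk(y-x_s)\Big).
$$
Using $\zeta\le1$, (6.4) and $\int k^2\le C\sqrt m$, we obtain
$$
\int\frac{|K|^2}gp(w)^2dw\le CL^2m^{3/2}. \tag{6.5}
$$
If instead we integrate first in $z$ and then in $w$, we can use $\int\zeta\le C\ell^3$ and $\sup_x\int k(x-y)\sigma(y)dy\le C$. This gives
$$
\iint\frac{|K|^2}gp(z)^2p(w)^2dz\,dw\le CL^2\sqrt m\,(1+m\ell^3)+C\sqrt m+C|\xi|\le C(L^2\sqrt m+|\xi|). \tag{6.6}
$$
By (2.3), $N^2\iiint g\,(\psi^-_{zw})^2\,dz\,dw\,d\lambda\le\mathcal G$. Cauchy–Schwarz with (6.5) proves the first estimate. Cauchy–Schwarz with (6.6) proves the second, since $\int_{\Gamma_m}(L^2\sqrt m+|\xi|)\psi^2d\lambda\le\mathcal Y$. ∎

In (6.6) the logarithm does not multiply $|\xi|$. This is the purpose of the normalization by $n_i$, and it allows a time step independent of $N$.

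## 7. The energy estimate

**Proposition 9.** *There is $\tau=\tau(f_0,T)>0$ such that, whenever $0\le t_0\le t_1\le t_*$ and $t_1-t_0\le\tau$,*
$$
\Lambda(t_0)^2\le e^{CL^2\sqrt m}\big(\Lambda(t_1)^{1/2}+e^{-m/20}\big).
$$

*Proof.* Write $[R]=\big|\int_{\Gamma_m}WUR\,d\lambda\big|$. The vector field $\mathcal T$ is divergence-free. The diffusion contributes to $\mathcal E'$ the quantity
$$
2\mathcal I+2\nu\int_{\Gamma_m}U\sum_i\nabla_{v_i}W\cdot\nabla_{v_i}U\,d\lambda\ge\mathcal I-C\mathcal X .
$$
Hence Lemma 4 and (5.8) give
$$
\mathcal E'\ge\mathcal I+c_0\mathcal G+\Big(\frac1{5\tau}-C\Big)\mathcal X-2\sum_{n=1}^6[R_n]. \tag{7.1}
$$
By (2.1) and (2.2),
$$
|b_1|+|b_2|\le C(j|K|)(x-y)\,\langle v\rangle\langle u\rangle\bar f(w),
$$
and $b_2=0$ for $|x-y|>2d$. We estimate the terms of (7.1) in five groups.

**(a) $R_1$, $R_2$, and the $U_{zw}$ part of $R_3$.** Let
$$
\Theta(z,\xi)=1_{|\xi|+1\le m}\big(\sqrt{W_z}\,|\nabla_vU_z|+\langle v\rangle\psi_z\big)(\xi).
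$$
By (2.3), $N\int\|\Theta(z,\cdot)\|^2dz\le C(\mathcal I/\nu+\mathcal X)$.

For $R_1$, apply (2.3) twice and use (5.9) and $\psi_{zw}\le\mathsf S_y\psi_{zw}$. For $R_2$, apply (2.3), integrate by parts in $v$, and use (5.8), (6.2) and (6.3). For the $U_{zw}$ part of $R_3$, use (2.3) and (6.2). The total is at most
$$
CN\int\|\Theta(z,\cdot)\|\big(\|\Sigma_1(z,\cdot)\|+\kappa\|\psi_z\|\big)dz .
$$
By Lemma 8, (5.12) and $\kappa\le N^{-1/2}$, this is at most
$$
C(\mathcal I+\nu\mathcal X)^{1/2}\Big(\frac{L^2m^{3/2}\mathcal G+\mathcal Y}{N\nu}\Big)^{1/2}\le\frac12\mathcal I+\frac{c_0}4\mathcal G+C\mathcal Y .
$$
The last step uses $L^2m^{3/2}/(N\nu)\le L^2/\sqrt m\le L^{-1/2}$. This is the only place where the noise is needed.

**(b) $R_4$.** By (6.2) and Lemma 8,
$$
[R_4]\le C\int_{\Gamma_m}\psi\,\Sigma_2\,d\lambda\le\frac{c_0}4\mathcal G+C\mathcal Y .
$$

**(c) The other parts of $R_3$.** By (5.9), (6.1) and (6.2), the $U_w$ part contributes at most
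$$
CN\iint|K(x-y)|p(z)p(w)\|\psi_z\|\|\psi_w\|\,dz\,dw\le CN\int\|\psi_z\|^2dz\le C\mathcal Y .
$$
Here we used Schur's test with the function $p$, since $\sup_x\int|K(x-y)|p(w)^2dw\le C$.

In the parts with $U$ and $U_z$, the kernel $b_1$ integrates to zero in $u$. Also $\int|b_2|\,dw\le Cd\langle v\rangle$. By (5.9), (6.3) and (5.12), these parts contribute at most
$$
CdN\int\big(p(z)\|\psi\|+\langle v\rangle\|\psi_z\|\big)\|\psi_z\|\,dz\le Cd\sqrt N\,\mathcal Y\le C\mathcal Y .
$$

**(d) $R_5$ and the $U_w$ part of $R_6$.** We have $\int|b_2|f(z)\,dz\le Cd\langle u\rangle\bar f(w)$. By (6.2), (6.3) and (5.12), the contribution is at most
$$
C(\kappa+\nu+d)N\,\|\psi\|\int p(w)\|\psi_w\|\,dw\le C(\kappa+\nu+d)\sqrt N\,\mathcal Y\le C\mathcal Y .
$$

**(e) The $U$ part of $R_6$.** Let $\mathbf m=\int vf\,dv$. Then
$$
\iint b_2f(z)\,dv\,du=N\nabla j(x-y)\cdot\big(\mathbf m(x)\rho(y)-\rho(x)\mathbf m(y)\big).
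$$
By (2.1), $\rho$ and $\mathbf m$ are Lipschitz and bounded by $C\sigma$. The expression above is therefore bounded by $C\sigma(x)|x-y|^{-1}1_{|x-y|\le2d}$. By (6.3), the contribution is at most $CNd^2\mathcal E\le C\mathcal Y$.

Inserting (a)–(e) into (7.1) gives $\mathcal E'\ge\mathcal X/(5\tau)-C\mathcal Y$, with $C$ independent of $\tau$. Choose $\tau\le1/(5C)$. Then (5.11) gives
$$
\mathcal E'\ge-CL^2\sqrt m\,\mathcal E-CN^2e^{-m/20}.
$$
Integrate from $t_0$ to $t_1$. Since $W(\emptyset)=1$, we have $\Lambda(t_0)^2\le\mathcal E(t_0)$. By (5.11), $\mathcal E(t_1)\le C\Lambda(t_1)^{1/2}$. The factor $CN^2$ is absorbed into $e^{CL^2\sqrt m}$. ∎

## 8. Proofs of the main results

**Proof of Theorem 2.** Suppose first that $\int\Phi(t_*)f(t_*)^{\otimes N}\le2e^{-m}$. Then $\Lambda(t_*)\le e^{-m/10}$ by (3.1).

We have $L^2\sqrt m\le m/\sqrt L$. So for each fixed $0<\gamma\le1/10$ and all large $N$, Proposition 9 gives
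$$
\Lambda(t_1)\le e^{-\gamma m}\quad\Longrightarrow\quad\Lambda(t_0)\le e^{-\gamma m/5}.
$$
After at most $\lceil T/\tau\rceil$ steps we obtain $\Lambda(0)\le e^{-2cm}$, for some $c=c(f_0,T)>0$.

Let $Z^\varepsilon$ be the regularized process. The function $\Phi(0)$ is the conditional expectation of $\Phi(t_*,Z^\varepsilon_{t_*})$ given $Z_0$. On $\Omega_m$ we have $J(Z_0)=1$. By (3.1) and Stirling's formula,
$$
\mathbb E\big[1_{\Omega_m}\Phi(t_*,Z^\varepsilon_{t_*})\big]\le C\sqrt N\,e^{-2cm}\le e^{-cm}.
$$

Now let $\varepsilon\to0$ at fixed $N$, keeping the same initial data and Brownian motions. The Coulomb trajectory has no collisions, and the forces converge in $C^1$ away from the origin. Hence $Z^\varepsilon_{t_*}\to Z_{t_*}$ almost surely, and the bound holds for (1.1).

Both $f(t_*)^{\otimes N}$ and $\mathbb P(\Omega_m\cap\{Z_{t_*}\in\cdot\})$ are symmetric measures. Approximate the symmetrization of $1_{\mathcal A}$, in $L^1$ of their sum, by smooth symmetric functions with values in $[0,1]$. This proves the theorem. ∎

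**Proof of Theorem 1.** Take $m=L^5$. Let $F$ be the law of $Z_t$ and let $\bar F=f(t)^{\otimes N}$. Let $\mathcal A$ be the symmetric set on which $dF>e^m\,d\bar F$, with densities taken with respect to $F+\bar F$. Then $\bar F(\mathcal A)\le e^{-m}$. By Theorem 2,
$$
F(\mathcal A)\le e^{-cm}+\mathbb P(\Omega_m^c)\le Cm^3/N\le1/2 .
$$

The conditioned law $F(\cdot\mid\mathcal A^c)$ is symmetric and bounded by $2e^m\bar F$. Its relative entropy with respect to $\bar F$ is therefore at most $m+1$. By superadditivity, its $k$-particle marginal has relative entropy at most $(m+1)/\lfloor N/k\rfloor$ with respect to $f(t)^{\otimes k}$. Pinsker's inequality gives
$$
\|F_{N,k}(t)-f(t)^{\otimes k}\|_{\rm TV}\le2F(\mathcal A)+C\sqrt{km/N}. \tag{8.1}
$$
This proves the first estimate.

By Hoeffding's inequality, the event in the second estimate has $\bar F$-probability at most $2e^{-2m}\le e^{-m}$. Theorem 2 then bounds its probability by $e^{-cm}+Cm^3/N$. ∎

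**Proof of Corollary 3.** Define $\mathcal A$ as above, using the time-$t$ law $F'$ of $\mathbb P'$ in place of $F$. For any event $\mathcal B$, the entropy inequality gives
$$
\mathbb P'(\mathcal B)\le\frac{I+\log2}{\log(1/\mathbb P(\mathcal B))}.
$$
Apply it to $\mathcal B=\Omega_m\cap\{Z_t\in\mathcal A\}$. Since the initial laws agree, Theorem 2 gives
$$
F'(\mathcal A)\le \frac{Cm^3}N+\frac{I+\log 2}{cm}\le \frac{C(1+I)}m .
$$
If $F'(\mathcal A)\le1/2$, the argument for (8.1) applies to $F'$. Otherwise the claimed bound is trivial. ∎
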